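\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HH}{\mathrm{H}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notations}{Notations}

\begin{document}

\title{Reconstruction of character varieties: a converse to Goldman's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14D20, 53D30, 57K20.}

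\begin{abstract}
A curve system is a family of Hamiltonians indexed by the non-separating simple closed curves of a closed oriented surface, which is permuted by the mapping class group and in which disjoint curves Poisson commute. The curve functions of character varieties are examples. We prove that these two axioms force the existence of a gauge theory, provided that the rank of the Poisson bracket is at most $\lfloor g/100\rfloor^2$, where $g$ is the genus. More precisely, we construct from the brackets a canonical flat bundle of quadratic Lie algebras for which Goldman's formula holds and the Hamiltonian flows are twist flows. When the Hamiltonians give local coordinates on a symplectic manifold and the Lie algebra is semisimple, this manifold is generically locally isomorphic to a character variety. As an application, we characterize the Weil--Petersson--Goldman geometry of $\mathrm{PGL}_2$ in large genus as the only non-abelian one of dimension at most $6g-6$.
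\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\par \textbf{Character varieties and Goldman's formula}
\vspace{3mm}
\par This paper asks which properties single out the moduli spaces of flat connections on a surface among all Poisson manifolds. We begin by recalling their geometry. Let $\Sigma$ be a closed connected oriented surface of genus $g$ and let $G$ be a Lie group whose Lie algebra is \textit{quadratic}, that is, equipped with an invariant non-degenerate symmetric form $(\cdot,\cdot)$. A representation $\rho:\pi_1(\Sigma)\to G$ defines a local system $\fg_\rho$ of Lie algebras on $\Sigma$. At a good representation, the character variety $\mathcal{X}_G(\Sigma)$ is smooth with tangent space $\HH^1(\Sigma;\fg_\rho)$, and the cup product defines the Atiyah--Bott--Goldman symplectic form \cite{AB,Go84,Sikora}.

A conjugacy invariant function $F$ on $G$ and a closed curve $\gamma$ give a \textit{curve function} $f_\gamma([\rho])=F(\rho(\gamma))$. The gradient of $F$ defines a flat section $X_\gamma$ of $\fg_\rho$ along $\gamma$, and the differential of $f_\gamma$ is the class $[\gamma,X_\gamma]\in \HH_1(\Sigma;\fg_\rho)$. Extending Wolpert's work on Teichm\"uller space \cite{Wolpert}, Goldman proved two theorems in \cite{Go86}. The first is the formula
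\begin{equation}\label{eq_goldman}
\{f_\gamma,f_\delta\}=\sum_{p\in\gamma\cap\delta}\varepsilon(p)\,\big(X_\gamma(p),X_\delta(p)\big),
\end{equation}
where $\varepsilon(p)$ is the sign of the intersection. The second says that, for $\gamma$ simple, the Hamiltonian flow of $f_\gamma$ is a \textit{twist flow}: it cuts the flat bundle along $\gamma$ and glues it back by $\exp(tX_\gamma)$.

Formula \eqref{eq_goldman} has been extended to functions of several curves \cite{CFW} and to arcs on surfaces with boundary \cite{Nie}. Korinman \cite{Korinman} expressed the bracket of the stated character varieties of marked surfaces, and thereby that of Fock and Rosly \cite{FR}, as an intersection form in twisted homology. The formula is also the classical limit of the commutator in skein algebras \cite{Turaev}. All these works start from a group. Here we start from the brackets and look for the group.

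\vspace{3mm}
\par \textbf{Curve systems}
\vspace{3mm}
\par In this paper, a \textit{curve} is an isotopy class of oriented non-separating simple closed curve in $\Sigma$, together with a label taken in a fixed set. The labels only serve to allow several functions on the same geometric curve. The mapping class group $\Mod(\Sigma)$ acts on curves and does not change the labels.

\begin{definition}
Let $K$ be a Poisson field of characteristic zero on which $\Mod(\Sigma)$ acts by Poisson automorphisms. A \textit{curve system} is a family of elements $f_\gamma\in K$, indexed by the curves, such that:
\begin{enumerate}
\item $\phi(f_\gamma)=f_{\phi(\gamma)}$ for every $\phi\in\Mod(\Sigma)$;
\item $\{f_\gamma,f_\delta\}=0$ whenever $\gamma$ and $\delta$ have disjoint representatives.
\end{enumerate}
Its \textit{rank} is the rank over $K$ of the infinite matrix $(\{f_\gamma,f_\delta\})_{\gamma,\delta}$.
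\end{definition}

If $K$ is the field of meromorphic functions on a connected Poisson manifold $M$, the rank is at most $\dim M$. The two axioms are what remains, in the classical limit, of any theory of skein type in which curves define operators, diffeomorphisms permute them and disjoint curves commute. They mention no group, no bundle and no skein relation.

\begin{definition}
A \textit{Goldman model} of a curve system is a local system $\cL$ of finite dimensional $K$-vector spaces on $\Sigma$, with a flat non-degenerate symmetric form $(\cdot,\cdot)$ and a flat section $X_\gamma$ along each curve $\gamma$, such that \eqref{eq_goldman} holds for all pairs of curves. An \textit{isomorphism} of models is an isomorphism of local systems preserving these data.
\end{definition}

\vspace{3mm}
\par \textbf{Main results of the paper}
\vspace{3mm}
\par Our main result is a converse to both theorems of Goldman.

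\begin{theorem}\label{theorem1}
Let $m\geq1$ be an integer and suppose that $g\geq 100m$. Consider a curve system of rank $r\leq m^2$.
\begin{enumerate}
\item It admits a Goldman model. The model $\cL$ of minimal rank is unique up to unique isomorphism, and its rank $d$ satisfies $d\leq 3r/5g$.
\item The local system $\cL$ carries a canonical flat Lie bracket for which $(\cdot,\cdot)$ is invariant.
\item The Hamiltonian flows are twist flows. Namely, for each curve $\gamma$, the derivation $\{f_\gamma,\cdot\}$ of $K$ lifts to a derivation $\nabla^\gamma$ of the local system of quadratic Lie algebras $\cL|_{\Sigma\setminus\gamma}$, and the limits of $\nabla^\gamma$ on the two sides of $\gamma$ differ by $\ad(X_\gamma)$.
\end{enumerate}
\end{theorem}

We call the fibre $\fg$ of $\cL$ the \textit{gauge algebra} of the curve system.

For the geometric consequences, let $\KK$ be $\mathbb{R}$ or $\mathbb{C}$. A \textit{symplectic curve system} is a connected $\KK$-analytic symplectic manifold $M$, with an action of $\Mod(\Sigma)$ by analytic symplectomorphisms and a curve system made of analytic functions whose differentials span the cotangent space at some point. Here $K$ is the fraction field of the ring of analytic functions. The basic example is Teichm\"uller space with its length functions. A property holds at a \textit{generic} point if it holds on a dense open subset.

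\begin{theorem}\label{theorem2}
Let $M$ be a symplectic curve system with $\dim M\leq m^2$ and $g\geq100m$, whose gauge algebra is semisimple. Then a generic point of $M$ has a neighborhood $U$ with an open symplectic embedding
$$U\hookrightarrow\mathcal{X}_G(\Sigma),\qquad x\mapsto[\rho_x],$$
where $G$ is the group of $\KK$-points of an adjoint semisimple group with quadratic Lie algebra. For each curve $\gamma$, near a generic point of $U$, one has $f_\gamma(x)=F_\gamma(\rho_x(\gamma))$ for some germ $F_\gamma$ of conjugacy invariant function on $G$.
\end{theorem}

The hypothesis on the gauge algebra can be traded for hypotheses on $M$. We call $M$ \textit{irreducible} if the $K$-vector space spanned by the Hamiltonian vector fields of the $f_\gamma$ has no non-zero proper subspace stable under $\Mod(\Sigma)$. We call $M$ \textit{abelian} if the minimal model is a constant local system of abelian Lie algebras. In that case $\{f_\gamma,f_\delta\}=(\gamma\cdot\delta)(X_\gamma,X_\delta)$, so any two curves with zero algebraic intersection commute.

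\begin{corollary}[Reconstruction of character varieties]\label{corollary1}
Let $C\geq1$ and $g\geq 2\cdot10^4C^3$. An irreducible symplectic curve system of dimension at most $Cg$ is either abelian or, in the sense of Theorem \ref{theorem2}, locally the character variety of a semisimple group.
\end{corollary}

\begin{corollary}\label{corollary2}
Let $g\geq10^5$ and let $M$ be a non-abelian symplectic curve system. Then $\dim M\geq 6g-6$. If equality holds, the conclusion of Theorem \ref{theorem2} holds with $G$ equal to $\mathrm{PGL}_2(\mathbb{C})$, $\mathrm{PGL}_2(\mathbb{R})$ or $\mathrm{SO}(3)$.
\end{corollary}

We have not tried to optimize the constants, and we prove nothing in small genus. Gauge algebras need not be reductive, since Goldman's theorems apply for instance to $\mathrm{PSL}_2(\mathbb{R})\ltimes\mathfrak{sl}_2(\mathbb{R})$. Theorem \ref{theorem1} covers such cases, but we identify $M$ locally with a character variety only in the semisimple case.

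\vspace{3mm}
\par \textbf{Organization of the paper}
\vspace{3mm}
\par In Section \ref{sec_local}, we construct the local system on subsurfaces. When two subsurfaces of large genus cross along a single square, the matrix of brackets between their curves has a rank $d$ which does not depend on the subsurfaces. This attaches a vector space of dimension $d$ to each arc. The spaces attached to the three sides of a triangle are canonically isomorphic, and this defines the parallel transport.

In Section \ref{sec_goldman}, we construct the symmetric form, glue the local systems and prove \eqref{eq_goldman}. In Section \ref{sec_lie}, the Jacobi identity is used for the first time: the Lie bracket is the skew-symmetric part of the Hessian of a curve function. In Section \ref{sec_symplectic}, we prove Theorem \ref{theorem2} and the corollaries.

In Appendix \ref{appendix_generation}, we show that the Hamiltonian vector fields are spanned by those of curves lying in standard subsurfaces of small genus. This is where the bound on the rank is needed. In Appendix \ref{appendix_comparison}, we compare our results and methods with earlier ones.

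\section{The local system of a curve system}\label{sec_local}

\begin{notations}
We fix a curve system as in Theorem \ref{theorem1} and set $k:=8m$, so that $g\geq 12.5k$. The $K$-vector space with basis $(e_\gamma)_\gamma$ carries the alternating form $\langle e_\gamma,e_\delta\rangle:=\{f_\gamma,f_\delta\}$. Let $V$ be its quotient by the kernel of this form. Then $\dim V=r$ and $\Mod(\Sigma)$ acts semilinearly on $V$. For a subsurface $S$, let $E(S)\subset V$ be the span of the $e_\gamma$ with $\gamma\subset S$. Disjoint subsurfaces give orthogonal subspaces. Inclusions, dimensions and ranks of pairings between such subspaces are preserved by orientation preserving homeomorphisms of $\Sigma$.
\end{notations}

\subsection{Blocks and bands}

\begin{definition}
A \textit{block} is a compact connected subsurface $B$ with one boundary component. We write $g(B)$ for its genus and $B^c$ for the closure of its complement. The block is \textit{large} if $g(B)\geq k$, \textit{balanced} if $k+3\leq g(B)\leq g-k$, and \textit{admissible} if $3k\leq g(B)\leq g-4k$.

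An \textit{arc} of a block is a properly embedded oriented arc which does not separate it. If $a$ is an arc of $B^c$, we write $B+a$ for the union of $B$ and a thin band along $a$. We call $(B+a,C+\alpha)$ a \textit{crossing pair} if $B$ and $C$ are large and the two subsurfaces meet only in one square, where $a$ crosses $\alpha$.
\end{definition}

Let $\Sigma^\circ$ be the complement of an open disc in $\Sigma$. We view it as the double cover of a rectangle, branched over $N:=2g+1$ points numbered along a horizontal line. For odd $i\leq j$, let $S_{i,j}$ be the preimage of a vertical strip containing the points $i,\ldots,j$. It is a block of genus $(j-i)/2$. The group $\Mod(\Sigma^\circ)$ is generated by the \textit{Humphries twists} \cite[Section 4.4]{FM}. These are the Dehn twists along the preimages of the segments $[p,p+1]$ and along one lift of a circle surrounding the first four points.

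\begin{proposition}\label{prop_generation}
\begin{enumerate}
\item Let $a$ be an arc of a block $S$. Let $C+\alpha\subset S$, where $C$ is large and disjoint from $a$, and $\alpha$ crosses $a$ once. Then $E(S)=E(C+\alpha)+E(S\setminus a)$.
\item Let $B\subset B'$ be large blocks with $g(B')=g(B)+2$. There are arcs $a_1,\ldots,a_4$ of $B^c$ such that $E(B')=\sum_iE(B+a_i)$.
\item If $i\leq i'\leq j'\leq j$ are odd and $S_{i',j'}$ is large, then $E(S_{i,j})=E(S_{i,j'})+E(S_{i',j})$.
\end{enumerate}
\end{proposition}

We prove Proposition \ref{prop_generation} in Appendix \ref{appendix_generation}.

\begin{lemma}\label{lemma_rank}
There is an integer $d$ such that, for every crossing pair, the pairings $E(B+a)\times E(C+\alpha)\to K$ and $E(B+a)\times E(B^c)\to K$ both have rank $d$. Moreover $2d(g-2k)\leq r$, and hence $d\leq 3r/5g$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop_generation}(1), we have $E(B^c)=E(C+\alpha)+E(B^c\setminus a)$, and the last term is orthogonal to $E(B+a)$. So the two ranks agree, and they depend only on $g(B)$. By symmetry they depend only on $g(C)$. Replacing first $g(C)$ and then $g(B)$ by $k$, we see that they are constant.

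Now let $B$ and $C$ be disjoint blocks of genus $k$. Then $C^c$ is obtained from $B$ by adding $2(g-2k)$ bands $a_i$. Extend their co-cores to arcs $\alpha_i$ ending on $C$. The pairing between $E(B+a_i)$ and $E(C+\alpha_j)$ has rank $d$ if $i=j$ and vanishes otherwise. This gives the first inequality, and the second follows from $g-2k\geq0.84g$.
\end{proof}

\begin{lemma}\label{lemma_connected}
Let $\Omega$ be $\Sigma$ or the complement of a curve. Any two admissible blocks of $\Omega$ are joined by a sequence of admissible blocks of $\Omega$ in which consecutive terms are nested up to isotopy.
\end{lemma}

\begin{proof}
We use the method of \cite{Putman}. Fix a block $R\subset\Omega$ of genus $3k$. Every admissible block contains a translate of $R$ by $\Mod(\Omega)$, so it suffices to join $R$ to $\phi(R)$ for $\phi$ in a generating set. The generators of \cite[Section 4.4]{FM} can be placed so that each is supported either outside $R$ or in a block of genus $3k+1$ containing $R$. The claim is clear in both cases.
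\end{proof}

\subsection{Triangles and quadrilaterals}

Fix a balanced block $R$. For an arc $a$ of $R$, let $W_a\subset E(R)^*$ be the space of linear forms $\langle\cdot,u\rangle$ with $u\in E(R^c+a)$, and let $N_a\subset E(R)$ be its annihilator. These spaces do not change when the ends of $a$ slide along $\partial R$. Since $R$ contains a subsurface forming a crossing pair with $R^c+a$, Lemma \ref{lemma_rank} gives $\dim W_a=d$. For the same reason:
\begin{equation}\label{eq_base}
\text{$W_a$ is already the image of $E(B+a')$, for any large $B\subset R^c$ and any arc $a'$ of $B^c$ with $a'\cap R=a$.}
\end{equation}

We now slide the ends of all arcs to a point $*\in\partial R$. Disjoint arcs have connected complement if and only if their classes in $\HH_1(R;\mathbb{Q})$ are independent. A \textit{polygon} is a map from a convex polygon to $R$ which sends the vertices to $*$ and is otherwise injective, except that it may identify pairs of sides. Its \textit{edges} are its sides and diagonals. It is \textit{good} if the three edges joining any three vertices span a plane in $\HH_1(R;\mathbb{Q})$ and none of them is null-homologous. For a triangle, we thus require that two sides be independent.

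\begin{lemma}\label{lemma_triangle}
\begin{enumerate}
\item If $a_1,\ldots,a_n$ are disjoint arcs whose complement in $R$ is connected of genus at least $k$, the sum of the $W_{a_i}$ is direct. This applies in particular to any $n\leq3$ disjoint arcs with independent classes.
\item If $a,b,c$ are the sides of a good triangle, then $W_c\subset W_a\oplus W_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a large block $C$ in the complement, and arcs $\alpha_i$ of $C^c$, lying in $R$, such that $\alpha_i$ crosses $a_i$ once and misses the other $a_j$. Restriction of linear forms to $E(C+\alpha_i)$ is injective on $W_{a_i}$ by Lemma \ref{lemma_rank}, and vanishes on $W_{a_j}$ for $j\neq i$.

(2) Complete $a_1=a$ and $a_2=b$ to four disjoint arcs such that $B':=R^c+a_1+\cdots+a_4$ is a block. By Proposition \ref{prop_generation}(2), the image of $E(B')$ in $E(R)^*$ has dimension at most $4d$. By (1) it equals $\bigoplus_iW_{a_i}$. Since $R^c+c$ can be isotoped into $R^c+a+b$, the space $W_c$ lies in this sum and vanishes on $E(C+\alpha_3)$ and $E(C+\alpha_4)$. Its last two components are therefore zero.
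\end{proof}

\begin{definition}
Let $\Lambda$ be a vector space of dimension $d$. A \textit{potential} on a good polygon is a family of isomorphisms $\theta_{ij}:\Lambda\to W_{ij}$, indexed by the oriented edges, such that $\theta_{ji}=-\theta_{ij}$ and $\theta_{ij}+\theta_{jl}=\theta_{il}$.
\end{definition}

By Lemma \ref{lemma_triangle}, the three spaces attached to a good triangle are pairwise complementary in a space of dimension $2d$. So on a good triangle, any one isomorphism $\theta_{ij}$ extends to a unique potential.

\begin{lemma}\label{lemma_quadrilateral}
Every good quadrilateral has a potential. Consequently, if a family of linear maps $\theta_{ij}:\Lambda\to E(R)^*$ satisfies the two relations above, and $\theta_{ij}$ is an isomorphism onto $W_{ij}$ for five of the six edges, then the same holds for the sixth.
\end{lemma}

\begin{proof}
Suppose first that the edges span a subspace of dimension $3$ in homology. Number the vertices $0,\ldots,3$, choose $\theta_{01}$, and extend it to the triangle $012$ and then to $023$. The injective map $\theta_{03}-\theta_{01}=\theta_{12}+\theta_{23}$ takes values in $(W_{01}+W_{03})\cap(W_{12}+W_{23})$. By Lemma \ref{lemma_triangle}, this intersection contains $W_{13}$ and has dimension at most $d$. So we obtain a potential.

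Suppose now that the edges span a plane $H$, and number the vertices $1,\ldots,4$. Cut $R$ along the sides. Since $\dim\HH_1(R;\mathbb{Q})>2$, one of the other pieces contains a loop based at $*$ whose class is not in $H$. This piece is adjacent to some side $s$ of the quadrilateral, and its homology relative to the vertices is generated by the sides of the triangles with base $s$. So we can attach along $s$ a triangle whose two other sides are not in $H$. We get a pentagon with a new vertex $0$, and the first case applies to each of its quadrilaterals containing $0$. Choose $\theta_{01}$ and define $\theta_{0i}$ using the triangle $01i$. The quadrilateral $01ij$ shows that $\theta_{ij}:=\theta_{0j}-\theta_{0i}$ is an isomorphism onto $W_{ij}$. This is the required potential.

For the last assertion, the five edges form two triangles with a common edge. By uniqueness on triangles, the family coincides on both with the potential which extends its value on the common edge. By additivity it does so on the sixth edge as well.
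\end{proof}

\subsection{Charts}

\begin{notations}
If $\cL$ is a local system and $a$ is a path, $\cL(a)$ denotes the space of flat sections along $a$. Given flat sections $X_\gamma$ and a formal combination $v=\sum t_\gamma e_\gamma$, we write $c(v):=\sum t_\gamma[\gamma,X_\gamma]$ and
$$c(v)\cap a:=\sum_\gamma t_\gamma\sum_{p\in\gamma\cap a}\varepsilon(p)X_\gamma(p)\ \in\cL(a).$$
If the curves lie in $B+a$, the image of $c(v)$ in $\HH_1(B+a,B;\cL)=\cL(a)$ is called the \textit{flux} of $v$.
\end{notations}

\begin{definition}
A \textit{chart} on a balanced block $R$ is a local system $\cL$ on $R$, with a flat section $X_\gamma$ along each curve $\gamma\subset R$, such that for every arc $a$ the formula $v\mapsto c(v)\cap a$ defines a surjection $E(R)\to\cL(a)$ with kernel $N_a$.
\end{definition}

A chart has rank $d$. Since a homology class is determined by its intersections with the arcs, the map $c:E(R)\to\HH_1(R;\cL)$ is well defined.

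\begin{proposition}\label{prop_chart}
\begin{enumerate}
\item Every balanced block $R$ has a chart. If $S\supset R$ is a block with $g(S)\geq g(R)+k$, the chart can be defined over the subfield $K_S$ generated by the $\{f_\gamma,f_\delta\}$ with $\gamma,\delta\subset S$.
\item Let $\cL$ be a chart and $\mathcal{N}$ a local system on $R$. Let $z$ be a linear map from the formal combinations of curves of $R$ to $\HH^1(R,*;\mathcal{N})$, such that $z(v)(a)=0$ whenever $a$ is an arc and $v\in N_a$. There is a unique morphism $h:\cL\to\mathcal{N}$ such that $z(v)(a)=h(c(v)\cap a)$ for all $v$ and all based loops $a$.
\item The chart is unique up to unique isomorphism. Its restriction to a balanced block $R'\subset R$ is the chart of $R'$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A \textit{cut system} is a family of $2g(R)$ disjoint arcs cutting $R$ into a polygon $P$, with successive sides $\partial R,s_1,\ldots,s_{4g(R)}$. The arcs form a basis of homology and two consecutive $s_i$ come from different arcs. Hence any three consecutive $s_i$ span a good quadrilateral. We call the diagonals $s_is_{i+1}$ the \textit{ears}.

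\textbf{Step 1.} Fix a cut system and an isomorphism $\theta_{s_1}:\Lambda\to W_{s_1}$. Extending it successively over the triangles cut off by the ears gives isomorphisms $\theta_{s_i}:\Lambda\to W_{s_i}$. Whenever $s_j=s_i^{-1}$, glue the fibres of $P\times\Lambda$ over these sides by $-\theta_{s_j}^{-1}\theta_{s_i}$. This gives a local system $\mathcal{M}$ on $R$. As $\HH_1(R,*;\mathcal{M})$ is the direct sum of the spaces $\mathcal{M}(a)$ over the arcs of the cut system, the $\theta_{s_i}$ define a linear map
$$\theta:\HH_1(R,*;\mathcal{M})\to E(R)^*.$$
Call an arc $a$ \textit{correct} if $\theta$ induces an isomorphism $\mathcal{M}(a)\to W_a$. By construction, the arcs and the ears of our cut system are correct.

\textbf{Step 2.} We show that all arcs are correct. Every arc belongs to a cut system, and any two cut systems are related by slides \cite{Bene}. A slide cuts off from $P$ the triangle bounded by an ear and two sides $a,b$, and glues it back along the other copy of $a$. It suffices to check that a slide preserves the correctness of all arcs and ears.

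The new arc is an old ear. After the cutting, each new ear is the fourth side of a quadrilateral spanned by three consecutive sides of the old polygon. The five other edges of this quadrilateral are correct, so Lemma \ref{lemma_quadrilateral} applies. After the gluing, one new ear is $a$. Each other new ear is a diagonal of a quadrilateral spanned by three consecutive sides of the new polygon, whose other diagonal is $a$ and whose fourth side was an ear before the gluing. Lemma \ref{lemma_quadrilateral} applies again.

\textbf{Step 3.} Let $\cL:=\mathcal{M}^*$ and let $\theta^*:E(R)\to\HH^1(R,*;\cL)$ be the transpose of $\theta$. For each arc $a$, the map $v\mapsto\theta^*(v)(a)$ is onto with kernel $N_a$. If $a$ misses a curve $\gamma$, then $e_\gamma\in N_a$. Such arcs generate $\pi_1(R\setminus\gamma,*)$, so $\theta^*(e_\gamma)$ comes from $\HH^1(R,R\setminus\gamma;\cL)\cong\HH^0(\gamma;\cL)$. It is therefore the intersection with $[\gamma,X_\gamma]$ for a flat section $X_\gamma$, and we have a chart.

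By \eqref{eq_base}, each $W_a$, viewed as a space of functions on the set of curves of $R$, is spanned by functions with values in $K_S$. The construction only uses linear algebra on these spaces, so it can be performed over $K_S$.

(2) For each arc $a$, there is a unique linear map $h_a:\cL(a)\to\mathcal{N}(a)$ such that $z(v)(a)=h_a(c(v)\cap a)$. Consider a good triangle with sides $a$, $b$ and $ab$, and trivialize both local systems over it. By Lemma \ref{lemma_triangle}(1), the pair $(x,y)=(c(v)\cap a,c(v)\cap b)$ takes all possible values. The cocycle identity reads $h_{ab}(x+y)=h_a(x)+h_b(y)$, so $h_a=h_b$. Applying this to the ears of a cut system, we see that the $h_{s_i}$ are restrictions of a single constant map on $P$. This map descends to the required morphism.

(3) Uniqueness follows from (2). An arc $a$ of $R'$ extends to an arc $a'$ of $R$ with $a'\cap R'=a$. On $E(R')$, the map $v\mapsto c(v)\cap a=c(v)\cap a'$ has kernel $E(R')\cap N_{a'}$. This is $N_a$ by \eqref{eq_base}. It has codimension $d$, so the map is onto.
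\end{proof}

\section{The Goldman formula}\label{sec_goldman}

\subsection{The intersection form}

\begin{lemma}\label{lemma_flux}
Let $\cL$ be a local system on a connected subsurface, with a flat bilinear form and flat sections $X_\gamma$ satisfying \eqref{eq_goldman}. Suppose that the subsurface contains a crossing pair. Then $\cL$ has rank at least $d$. If the rank is $d$, then:
\begin{enumerate}
\item the fluxes of the curves of each member of the pair span the fibre;
\item the form is symmetric, non-degenerate and determined by the sections $X_\gamma$;
\item if the subsurface is $\Sigma$, then $\cL$ restricts to a chart on every balanced block.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ and $v$ be combinations of curves in the two members of the pair, with fluxes $x$ and $y$. If the bands cross positively, \eqref{eq_goldman} gives $\langle u,v\rangle=(x,y)$ and $\langle v,u\rangle=-(y,x)$. This pairing has rank $d$, which proves everything except (3). For (3), let $a$ be an arc of $R$. If $u$ is supported in $R^c+a$ with flux $x$ and $v$ is supported in $R$, then $\langle v,u\rangle=(c(v)\cap a,x)$. By (1) and (2), we have $c(v)\cap a=0$ if and only if $v\in N_a$. As $N_a$ has codimension $d$, we have a chart.
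\end{proof}

\begin{proposition}\label{prop_form}
The chart of an admissible block $R$ has a unique flat non-degenerate symmetric form such that \eqref{eq_goldman} holds for all curves of $R$.
\end{proposition}

\begin{proof}
Glue to $R$, along an interval of $\partial R$ containing $*$, a block $B\subset R^c$ of genus $k$. The result is a balanced block $S$, whose chart $\cL$ restricts to that of $R$. Consider
$$\kappa:E(S)\xrightarrow{\ c\ }\HH_1(S;\cL)\to\HH_1(S,B;\cL)=\HH_1(R,*;\cL).$$

The map $\kappa$ is onto. Indeed, let $a$ be an arc of $R$ ending on $B$, and let $\alpha$ be an arc of $S$ which misses $B$ and crosses $a$ once. The flux of $u\in E(B+a)$ is $\pm c(u)\cap\alpha$. As $(B+a,S^c+\alpha)$ is a crossing pair, this flux takes all values in $\cL(a)$. The spaces $\cL(a)$ generate $\HH_1(R,*;\cL)$.

The kernel of $\kappa$ is orthogonal to $E(R)$. Indeed, if $\kappa(u)=0$, then $c(u)$ is carried by $B$. So $u$ is orthogonal to $E(S^c+\alpha)$ for every arc $\alpha$ of $S$ missing $B$, and every curve of $R$ lies in such a subsurface $S^c+\alpha$.

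We can therefore define $z:E(R)\to\HH_1(R,*;\cL)^*=\HH^1(R,*;\cL^*)$ by $z(v)(\kappa(u)):=\langle v,u\rangle$. If $v\in N_a$, then $v$ is orthogonal to $E(B+a)$, so $z(v)(a)=0$. Proposition \ref{prop_chart}(2) gives a morphism $h:\cL\to\cL^*$, and we set $(x,y):=h(x)(y)$. Evaluating $z(e_\gamma)$ on $\kappa(e_\delta)=[\delta,X_\delta]$ gives \eqref{eq_goldman}. Since $R$ contains a crossing pair, Lemma \ref{lemma_flux} gives the remaining assertions.
\end{proof}

\subsection{Gluing the charts}

\begin{proof}[Proof of Theorem \ref{theorem1}(1)]
Put $i:=8k+1$ and $j:=N-8k$. The blocks $R_-:=S_{1,j}$ and $R_+:=S_{i,N}$ cover $\Sigma^\circ$. They are admissible, and so is their intersection $R_0:=S_{i,j}$. Gluing their charts along $R_0$ gives a local system $\cL$ on $\Sigma^\circ$ with a flat non-degenerate symmetric form. Let
$$Z\subset V\oplus\HH_1(\Sigma^\circ;\cL)$$
be the span of the pairs $(e_\gamma,[\gamma,X_\gamma])$ with $\gamma\subset R_-$ or $\gamma\subset R_+$. Since $c$ is well defined on $E(R_\pm)$, a linear relation in $V$ between curves of one of these two blocks also holds in $Z$.

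\textbf{Step 1.} We claim that $\langle u,v\rangle=\xi\cap\eta$ for all $(u,\xi),(v,\eta)\in Z$, where $\cap$ is the intersection form. By Proposition \ref{prop_generation}(3), the space $Z$ is spanned by the curves of $S_{1,i+2k}$, $R_0$ and $S_{j-2k,N}$. The first and the last of these blocks are disjoint, so both sides vanish on the corresponding pairs of curves. All other pairs lie in $R_-$ or in $R_+$, where Proposition \ref{prop_form} applies.

\textbf{Step 2.} We claim that each Humphries twist $\phi$ lifts to a semilinear automorphism of $\cL$ preserving $Z$. By Proposition \ref{prop_generation}(3), the space $Z$ is unchanged if we replace $j$ by $j-2$, or $i$ by $i+2$. After at most one such replacement, $\phi$ preserves $R_-$, $R_+$ and $R_0$. Pushing a chart forward by $\phi$ and twisting its scalars by $\phi$ gives a chart. By uniqueness, $\phi$ has a unique semilinear lift to each of the three charts which sends every $X_\gamma$ to $X_{\phi(\gamma)}$. These lifts glue, and the result preserves $Z$.

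The group $\Mod(\Sigma^\circ)$ is transitive on the curves of $\Sigma^\circ$ with a given label. So every curve $\gamma$ drawn in $\Sigma^\circ$ has a flat section $X_\gamma$ with $(e_\gamma,[\gamma,X_\gamma])\in Z$. By Step 1, formula \eqref{eq_goldman} holds for all curves drawn in $\Sigma^\circ$.

\textbf{Step 3.} We show that $\cL$ extends to $\Sigma$. Choose $Y=C+\alpha$ and $Y'=C+\alpha'$ in $\Sigma^\circ$, where $\alpha'$ is obtained by pushing a segment of $\alpha$ across the removed disc. Choose them so that there are subsurfaces $Y_1,Y_2\subset\Sigma^\circ$ forming crossing pairs with both, the crossing being before this segment for $Y_1$ and after it for $Y_2$. Corresponding curves of $Y$ and $Y'$ are isotopic in $\Sigma$, so they have the same brackets with the curves of $Y_1$ and $Y_2$. By Lemma \ref{lemma_flux}, their fluxes agree both before and after the segment. These fluxes span the fibre, so the holonomy around the disc is trivial. Choosing a representative in $\Sigma^\circ$ for each curve of $\Sigma$, we get a Goldman model of rank $d$. This rank is minimal by Lemma \ref{lemma_flux}.

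\textbf{Step 4.} Consider two models of rank $d$. They restrict to charts by Lemma \ref{lemma_flux}(3). So there is a unique isomorphism between the local systems which matches the sections $X_\gamma$ for $\gamma\subset R_\pm$. Let $R'\subset R$ be admissible. A morphism of local systems on $R$ is determined by its restriction to $R'$, so by Proposition \ref{prop_chart}(3) our isomorphism is one of charts on $R$ if and only if it is so on $R'$. By Lemma \ref{lemma_connected} it matches all the $X_\gamma$, and by Lemma \ref{lemma_flux}(2) it is an isometry.
\end{proof}

From now on $\cL$ denotes the minimal model. By uniqueness, every orientation preserving homeomorphism $\phi$ of $\Sigma$ has a unique semilinear lift to $\cL$ sending each $X_\gamma$ to $X_{\phi(\gamma)}$. We refer to this property as \textit{equivariance}.

\section{Lie structure}\label{sec_lie}

\begin{notations}
Let $D_\gamma:=\{f_\gamma,\cdot\}$ and $K_\gamma:=\ker D_\gamma$. By the Jacobi identity, $K_\gamma$ is a Poisson subfield of $K$. It contains $f_\delta$ whenever $\delta$ misses $\gamma$, and in this case $D_\gamma$ and $D_\delta$ commute.
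\end{notations}

\subsection{The local system along a Hamiltonian flow}

\begin{lemma}\label{lemma_connection}
For each curve $\gamma$, one has $\cL|_{\Sigma\setminus\gamma}=\cL^\gamma\otimes_{K_\gamma}K$, where $\cL^\gamma$ is the local system of $K_\gamma$-vector spaces generated by the sections $X_\delta$ with $\delta$ non-separating in $\Sigma\setminus\gamma$. On $\cL^\gamma$, the form takes values in $K_\gamma$.
\end{lemma}

\begin{proof}
An admissible block $R\subset\Sigma\setminus\gamma$ lies in a block $S$ of genus $g-1$ missing $\gamma$, and $K_S\subset K_\gamma$. By Proposition \ref{prop_chart}, the local system $\cL|_R$ has a $K_\gamma$-structure containing the $X_\delta$ with $\delta\subset R$. The fluxes of the curves of a crossing pair in $R$ span the fibre, and their products are brackets lying in $K_\gamma$. So this structure is generated by the $X_\delta$, and the form takes values in $K_\gamma$ on it. In particular, these structures are compatible with inclusions of blocks.

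Fix a block $R_1\subset\Sigma\setminus\gamma$ of genus $3k$. Its complement in $\Sigma\setminus\gamma$ has positive genus, so the fundamental group of this complement is generated by non-separating simple loops. Each of them lies in a one-holed torus. Hence $\pi_1(\Sigma\setminus\gamma)$ is generated by the fundamental groups of the admissible blocks containing $R_1$, and the $K_\gamma$-structure on $R_1$ extends to $\Sigma\setminus\gamma$. By Lemma \ref{lemma_connected}, the extension restricts to the above structure on every admissible block. Every non-separating curve of $\Sigma\setminus\gamma$ lies in such a block.
\end{proof}

\begin{definition}
Let $\nabla^\gamma:=1\otimes D_\gamma$, acting on the flat sections of $\cL^\gamma\otimes_{K_\gamma}K$. On a small disc cut in two by $\gamma$, the left and right halves give two operators on the space of flat sections. We denote their difference, left minus right, by $A_\gamma$.
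\end{definition}

Both operators lift $D_\gamma$ and are compatible with the form. So $A_\gamma$ is $K$-linear and skew, and is a flat section of $\mathfrak{so}(\cL)$ along $\gamma$. It remains to express $A_\gamma$ in terms of $X_\gamma$.

\subsection{The Hessian of a curve function}

Consider disjoint blocks $B,S_1,S_2,S_3$, with $B$ large and $g(S_i)>k$. Let $b$ be an arc of $B^c$ which runs successively through $S_1$, $S_2$ and $S_3$, along one arc of each. Put $L:=\cL(b)$. For a curve $\delta\subset S_i$, put
$$x(\delta):=[\delta,X_\delta]\cap b\in L,\qquad A(\delta):=[\delta,A_\delta]\cap b\in\mathfrak{so}(L).$$
By Lemma \ref{lemma_flux}(1), for each $i$ the vectors $x(\delta)$ with $\delta\subset S_i$ span $L$. So do the fluxes of the curves of $B+b$.

\begin{lemma}\label{lemma_hessian}
Let $\beta\subset B+b$ be a curve with flux $y$. There is a bilinear form $h$ on $L$ such that $h(x(\delta),x(\delta'))=D_\delta D_{\delta'}f_\beta$ whenever $\delta\subset S_i$, $\delta'\subset S_j$ and $i<j$. Moreover, for all $\delta\subset S_2$ and $x\in L$,
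\begin{equation}\label{eq_hessian}
(A(\delta)y,x)=h(x(\delta),x)-h(x,x(\delta)).
\end{equation}
\end{lemma}

\begin{proof}
For $\delta\subset S_i$, let $\nabla^\delta_-$ and $\nabla^\delta_+$ be the operators induced by $\nabla^\delta$ on $L$ along the parts of $b$ before and after $S_i$. Summing the jumps gives $\nabla^\delta_+-\nabla^\delta_-=A(\delta)$. By \eqref{eq_goldman} we have $D_\delta f_\beta=(x(\delta),y)$.

Let $\delta\subset S_i$ and $\delta'\subset S_j$ with $i<j$. Their union does not separate $\Sigma$, so $\nabla^\delta_+x(\delta')=0$ and $\nabla^{\delta'}_-x(\delta)=0$. Since $D_\delta$ and $D_{\delta'}$ commute,
$$(\nabla^\delta_+y,x(\delta'))=D_\delta D_{\delta'}f_\beta=D_{\delta'}D_\delta f_\beta=(x(\delta),\nabla^{\delta'}_-y).$$
The left side depends linearly on $x(\delta')$ and the right side depends linearly on $x(\delta)$. So this quantity equals $h_{ij}(x(\delta),x(\delta'))$ for a bilinear form $h_{ij}$, and for all $x\in L$,
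$$h_{ij}(x(\delta),x)=(\nabla^\delta_+y,x),\qquad h_{ij}(x,x(\delta'))=(x,\nabla^{\delta'}_-y).$$
The first identity gives $h_{12}=h_{13}$ and the second gives $h_{13}=h_{23}$. Let $h$ be the common form. For $\delta\subset S_2$ we get $(\nabla^\delta_+y,x)=h(x(\delta),x)$ and $(\nabla^\delta_-y,x)=h(x,x(\delta))$. Subtracting gives \eqref{eq_hessian}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}(2) and (3)]
Let $R$ be admissible and let $a$ be an arc of $R$. Since $g(R^c)\geq4k$, there is a configuration as above with $S_2=R$ and $b\cap R=a$. If $\sum t_\delta e_\delta\in N_a$, then $\sum t_\delta x(\delta)=0$. As the fluxes $y$ span $L$, formula \eqref{eq_hessian} gives $\sum t_\delta A(\delta)=0$. So Proposition \ref{prop_chart}(2) applies to the map sending $e_\delta$ to the intersection with $[\delta,A_\delta]$. It yields a unique morphism
$$\ad:\cL|_R\to\mathfrak{so}(\cL)|_R\qquad\text{such that}\qquad A_\delta=\ad(X_\delta)\text{ for all }\delta\subset R.$$
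By uniqueness, these morphisms are compatible with inclusions of blocks. Those of $R_-$ and $R_+$ therefore glue to a morphism on $\Sigma^\circ$, which extends to $\Sigma$. By Lemma \ref{lemma_connected}, we have $A_\gamma=\ad(X_\gamma)$ for every curve $\gamma$.

Set $[x,y]:=\ad(x)y$. The flat trilinear form $([x,y],x')$ is skew in $(y,x')$ by construction. It is skew in $(x,x')$ by \eqref{eq_hessian}. So it is alternating, which means that the bracket is skew-symmetric and the form is invariant.

Now fix a curve $\gamma$, and take the configuration inside a block of genus $g-1$ missing $\gamma$. The vectors $x(\delta)$ and $y$ then lie in $\cL^\gamma$ and span its fibre, and the elements $D_\delta D_{\delta'}f_\beta$ lie in $K_\gamma$. By Lemma \ref{lemma_hessian}, the trilinear form takes values in $K_\gamma$ on this fibre, and hence on all of $\cL^\gamma$. Thus $\nabla^\gamma$ is a derivation of the bracket. So is its jump $A_\gamma=\ad(X_\gamma)$. The vectors $x$ such that $\ad(x)$ is a derivation form a local subsystem of $\cL$ which contains all the $X_\gamma$, so it is $\cL$ by Lemma \ref{lemma_flux}(1). This is the Jacobi identity. Finally, \eqref{eq_hessian} shows that the bracket is determined by the model, so it is equivariant.
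\end{proof}

\section{The case of symplectic manifolds}\label{sec_symplectic}

In this section $M$ is a symplectic curve system. We identify $e_\gamma$ with the Hamiltonian vector field of $f_\gamma$. These fields span the tangent space at a generic point, so $r=\dim M$ and the only elements of $K$ killed by all $D_\gamma$ are the constants. Fix $*\in\partial\Sigma^\circ$ and let $\rho:\pi_1(\Sigma,*)\to\Aut(\fg)$ be the holonomy of $\cL$.

\subsection{The holonomy}

We use two results on $\Mod(\Sigma^\circ)$, both valid for $g\geq3$. Its complex linear representations of dimension less than $2g$ are trivial \cite{FH,Korkmaz}. Its non-trivial finite quotients have order at least $|\mathrm{Sp}_{2g}(\mathbb{F}_2)|$, which exceeds $2^{g^2}$ \cite{KP}.

\begin{lemma}\label{lemma_holonomy}
\begin{enumerate}
\item If $\fg$ is semisimple, then $\rho$ takes values in the identity component of the algebraic group $\Aut(\fg)$.
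\item If $\fg$ is abelian and $d^2<2g$, then $\rho$ is trivial, so $M$ is abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
A homomorphism $\sigma$ from $\pi_1(\Sigma,*)$ such that $\sigma\circ\phi=\sigma$ for all $\phi\in\Mod(\Sigma^\circ)$ is trivial. Indeed, the twist along a standard generator multiplies the dual generator by it.

(1) Let $\sigma:\pi_1(\Sigma,*)\to\mathfrak{S}_n$, with $n\leq d\leq g$, be the action on the vertices of the Dynkin diagram of $\fg\otimes\overline{K}$, and let $Q$ be its image. By equivariance, $\sigma\circ\phi$ is conjugate to $\sigma$ in $\mathfrak{S}_n$. So $\Mod(\Sigma^\circ)$ acts on $Q$ through a group of order at most $n!<2^{g^2}$. This action is trivial, and hence so is $\sigma$.

(2) Each $\nabla^\gamma$ extends to $\Sigma$, so it commutes with the operators $\rho(w)$. Take a minimal $K$-linear relation between them, with one coefficient equal to $1$. Commuting it with the $\nabla^\gamma$ shows that all its coefficients are constant. So the $\KK$-span of the $\rho(w)$ has dimension at most $d^2$. By equivariance, $\rho(w)\mapsto\rho(\phi(w))$ defines a $\KK$-linear action of $\Mod(\Sigma^\circ)$ on this span. This action is trivial, and hence so is $\rho$.
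\end{proof}

\subsection{Comparison with the character variety}

\begin{proof}[Proof of Theorem \ref{theorem2}]
\textbf{Step 1: the holonomy map.} In a basis of $\fg$, the bracket, the form and the holonomy are given by finitely many meromorphic functions. Choose curves whose Hamiltonian fields form a basis of $V$. The corresponding operators $\nabla^\gamma$ at $*$ define a meromorphic connection over $M$ which preserves the bracket and the form. On a small ball $U$ around a generic point, radial parallel transport identifies all the specializations of $\fg$ with one quadratic semisimple Lie algebra $\fg_0$ over $\KK$. Let $G$ be the group of $\KK$-points of its adjoint group. By Lemma \ref{lemma_holonomy}, we get an analytic family $\rho_x:\pi_1(\Sigma)\to G$ for $x\in U$.

In this trivialization, $\nabla^\gamma-D_\gamma$ is a derivation of $\fg_0$, so it is inner. By Theorem \ref{theorem1}(3), the derivative of $[\rho_x]$ along $e_\gamma$ is therefore the class in $\HH^1(\Sigma;\fg_{\rho_x})$ Poincar\'e dual to $[\gamma,X_\gamma]$, up to a universal sign. By \eqref{eq_goldman}, at a generic point the derivative $T_xM\to\HH^1(\Sigma;\fg_{\rho_x})$ preserves the symplectic forms. In particular it is injective.

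\textbf{Step 2: restriction to blocks.} Let $S$ be a balanced block. The group $\HH^1(S;\cL)\cong\HH_1(S,\partial S;\cL)$ is generated by the spaces $\cL(a)$ attached to the arcs, and the fluxes of the curves of $S^c+a$ span $\cL(a)$. So $V\to\HH^1(S;\cL)$ is onto. This means that
\begin{equation}\label{eq_submersion}
G\times U\to\Hom(\pi_1(S),G),\qquad(u,x)\mapsto u\,\rho_x|_S\,u^{-1},
\end{equation}
is generically a submersion. The good representations of a free group of rank at least two, that is the irreducible ones with trivial centralizer, form a non-empty Zariski open set \cite{Sikora}. So for generic $x$, the restriction $\rho_x|_{R_0}$ is good, and hence so is $\rho_x$. Shrinking $U$ around such a point, we get a symplectic embedding of $U$ onto a submanifold $Y$ of the smooth locus of $\mathcal{X}_G(\Sigma)$.

\textbf{Step 3: the curve functions.} By \eqref{eq_goldman} and Step 1, the derivative of $f_\gamma$ along a tangent vector is, up to the universal sign, the product of $X_\gamma$ with the logarithmic derivative of $\rho_x(\gamma)$. The vector $X_\gamma$ is fixed by $\rho_x(\gamma)$, so it is orthogonal to the directions of conjugation. Hence $df_\gamma$ vanishes along the fibres of $(u,x)\mapsto u\rho_x(\gamma)u^{-1}$. This map is generically a submersion by Step 2. So near a generic point, $f_\gamma(x)=F_\gamma(\rho_x(\gamma))$ for an invariant germ $F_\gamma$ with gradient $\pm X_\gamma$.

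\textbf{Step 4: $Y$ is open.} The germ $F_\gamma$ defines a curve function $\tilde f_\gamma$ on a neighborhood of $[\rho_x]$ in $\mathcal{X}_G(\Sigma)$. By Goldman's theorem and Step 1, its Hamiltonian field is tangent to $Y$. The same then holds for the brackets $\{\tilde f_\gamma,\tilde f_\delta\}$, which restrict to $\{f_\gamma,f_\delta\}$ on $Y$, and for any function of these brackets.

Let $w\in\pi_1(R_\pm)$ and let $S\supset R_\pm$ be a block of genus $g-3k$. Traces being taken in the adjoint representation, Proposition \ref{prop_chart}(1) gives $\tr\rho(w)\in K_S$. So on $Y$ this trace is a rational function, with rational coefficients, of finitely many $\{\tilde f_\gamma,\tilde f_\delta\}$ with $\gamma,\delta\subset S$. Both sides of this identity depend only on the restriction of the representation to $S$. Since \eqref{eq_submersion} is a submersion, the identity holds on a neighborhood in $\mathcal{X}_G(\Sigma)$ of a generic point of $Y$. Thus the Hamiltonian field of $\tr\rho(w)$ is tangent to $Y$.

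By Vinberg's theorem \cite{Vinberg}, an inclusion of reductive groups induces a finite map between the character varieties of a free group. For $\mathrm{GL}_d$, the traces generate the regular functions \cite{Procesi}. So, by Step 2, at a generic point the differentials of the above traces span the duals of $\HH^1(R_\pm;\fg_{\rho_x})$. As $\HH^0(R_0;\fg_{\rho_x})=0$, the Mayer--Vietoris sequence shows that
$$\HH^1(\Sigma;\fg_{\rho_x})\subset\HH^1(\Sigma^\circ;\fg_{\rho_x})\to\HH^1(R_-;\fg_{\rho_x})\oplus\HH^1(R_+;\fg_{\rho_x})$$
is injective. Hence these differentials span the cotangent space of $\mathcal{X}_G(\Sigma)$. Their Hamiltonian fields span the tangent space, so $\dim Y=\dim\mathcal{X}_G(\Sigma)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary1}]
Take $m:=\lceil\sqrt{Cg}\rceil$, so that $m\leq g/100C$. Theorem \ref{theorem1} applies, with $d\leq 3C/5$. Hence $4kd<g/5$ and $d^2<g$.

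Let $H:=\HH_1(\Sigma;\cL)$ and let $P\subset H$ be the span of the classes $[\gamma,X_\gamma]$. By \eqref{eq_goldman} we have $V=P/(P\cap P^\perp)$. Since $\dim H\leq2gd$, Lemma \ref{lemma_rank} gives
$$\operatorname{codim}P+\dim(P\cap P^\perp)=\dim H-\dim V\leq4kd.$$
For a non-zero local subsystem $\mathcal{I}\subset\cL$, let $H_{\mathcal{I}}$ be the image of $\HH_1(\Sigma;\mathcal{I})$ in $H$. We have $\dim\HH_1(\Sigma;\mathcal{I})\geq2g-2$ and $\dim\HH_2(\Sigma;\cL/\mathcal{I})\leq d$, so $\dim H_{\mathcal{I}}\geq2g-2-d>4kd$. Therefore the image $V_{\mathcal{I}}$ of $H_{\mathcal{I}}\cap P$ in $V$ is non-zero. If moreover $\mathcal{I}\neq\cL$, then $V_{\mathcal{I}}$ is orthogonal to the non-zero space $V_{\mathcal{I}^\perp}$, so it is a proper subspace.

Take for $\mathcal{I}$ the radical or the derived algebra. Then $V_{\mathcal{I}}$ is stable under $\Mod(\Sigma)$ by equivariance. By irreducibility, each of these two ideals is $0$ or $\fg$. So $\fg$ is semisimple or abelian, and we conclude by Theorem \ref{theorem2} and Lemma \ref{lemma_holonomy}(2).
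\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary2}]
Suppose that $\dim M\leq6g-6$. Theorem \ref{theorem1} applies with $m=\lceil\sqrt{6g}\rceil$ and gives $d\leq3$. By Lemma \ref{lemma_holonomy}(2), the alternating form $([x,y],z)$ is non-zero. So $d=3$ and this form is a volume form. Then $[\fg,\fg]=\fg$, so $\fg$ is a form of $\mathfrak{sl}_2$. Theorem \ref{theorem2} applies, and shows in particular that $\dim M=6g-6$.
\end{proof}

\appendix

\section{Branched covers and proof of Proposition \ref{prop_generation}}\label{appendix_generation}

Let $S$ be a large block, presented as a double cover of a disc branched over $n=2g(S)+1$ points. Join the branch points to the boundary by disjoint rays, which order them cyclically. Each ray lifts to an arc of $S$. After a homeomorphism, the points are regularly spaced on a circle and the rays are radial. For a cyclic interval $I$ of branch points, let $S_I$ be the preimage of a thin neighborhood of the circular arc through $I$. It meets only the lifted rays of the points of $I$. Put $l:=4m+1$, so that $n\geq16m+1\geq2l+4$.

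\begin{lemma}\label{lemma_cyclic}
One has $E(S)=\sum_{|I|=l}E(S_I)$.
\end{lemma}

\begin{proof}
Let $U_j:=\sum_{|I|=j}E(S_I)$. These spaces increase with $j$. Call a Dehn twist \textit{short} if it is supported in some $S_J$ with $|J|\leq4$. Such a twist fixes $S_I$ if $I\cap J=\emptyset$ and maps it into $S_{I\cup J}$ otherwise. So it maps $U_j$ into $U_{j+3}$. The Humphries twists of $S$ are short, and so are those of $S_I$ for $|I|$ odd.

Since $\dim V\leq m^2$, one of the $m$ integers $j=2,5,\ldots,3m-1$ satisfies $\dim(U_{j+3}/U_j)\leq m$. Fix this $j$, and let $y_1,y_2,\ldots$ be the images in $U_{j+3}/U_j$ of the spaces $E(S_I)$, for the successive intervals $I$ of length $j+3$. For some $0\leq t\leq m$, we have $y_{t+1}\subset y_1+\cdots+y_t$. The rotation of the disc lifts to $S$ and extends to $\Sigma$. It induces a semilinear automorphism of $U_{j+3}/U_j$ sending $y_i$ to $y_{i+1}$. So $y_1+\cdots+y_t$ is invariant under this automorphism and is the whole quotient. The first $t$ intervals cover at most $j+2+t\leq l$ points. Hence
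\begin{equation}\label{eq_cyclic}
U_{j+3}\subset U_j+E(S_J)\qquad\text{for every interval $J$ of length $l$.}
\end{equation}

Let $I$ be an interval of odd length $l+4$, and choose $J$ of length $l$ disjoint from $I$. The Humphries twists of $S_I$ preserve $E(S_J)$, so by \eqref{eq_cyclic} they preserve $U_j+E(S_J)$. This space contains $e_\gamma$ for one curve $\gamma\subset S_I$ of each label. As $\Mod(S_I)$ is transitive on the curves of $S_I$ with a given label, it contains $E(S_I)$. We conclude that $U_{l+3}\subset U_l$. So $U_l$ is preserved by the Humphries twists of $S$, and the same argument gives $U_l=E(S)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_generation}]
(1) The triple $(S,a,C+\alpha)$ is determined up to homeomorphism by $g(S)$ and $g(C)$, as one sees by cutting $S$ along $a\cup\partial(C+\alpha)$. So we may assume that $a$ is the lifted ray of a branch point $p$, and that $C+\alpha=S_J$ for an interval $J$ of length $2g(C)+2$ having $p$ as one of its two middle points. An interval of length $l$ either misses $p$ or is contained in $J$. We conclude by Lemma \ref{lemma_cyclic}.

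(2) Take $S=B'$. Since $2g(B)+1\geq4(l-1)$, we can choose four rays such that consecutive ones are separated by at least $l-1$ other rays. Cutting $B'$ along their lifts leaves a block of genus $g(B)$, which we may assume to be $B$. Cutting along all but the $i$-th leaves a subsurface $B+a_i$. An interval of length $l$ contains at most one of the four rays, so Lemma \ref{lemma_cyclic} gives the result.

(3) Take $S=S_{i,j}$. Draw vertical rays going up from $k$ of the points $i',\ldots,j'$, and going down from all the other points. In the resulting cyclic order, the points smaller than $i'$ and the points larger than $j'$ form two intervals, separated on both sides by at least $k\geq l$ points. So an interval of length $l$ misses one of them. Cutting $S$ along the lifted rays of the first interval gives $S_{i',j}$ up to isotopy, and cutting along those of the second gives $S_{i,j'}$. We conclude by Lemma \ref{lemma_cyclic}.
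\end{proof}

\section{Comparison with other reconstruction theorems}\label{appendix_comparison}

It is classical that a representation can be recovered from functions on loops which satisfy the right identities. Giles \cite{Giles} reconstructs a gauge potential from Wilson loops satisfying the Mandelstam identities, which are the trace identities of Procesi \cite{Procesi}. Luo \cite{Luo} characterizes the $\mathrm{SL}_2$ characters among the functions on simple closed curves by explicit relations supported in one-holed tori and four-holed spheres. In these results the relations are given in advance and encode the group. In Theorem \ref{theorem1} they are replaced by a bound on the rank, and the Lie algebra is part of the conclusion.

Our starting point was Korinman's description \cite{Korinman} of the cotangent spaces of stated character varieties as twisted homology groups, compatible with cutting into triangles and with the intersection form. Sections \ref{sec_local} and \ref{sec_goldman} reverse this construction. A large block plays the role of a boundary arc, and the curves of $B+a$ replace the functions of the holonomy along $a$.

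The principle that small actions of $\Mod(\Sigma)$ are rigid is well established for linear representations \cite{FH,Korkmaz}; see \cite{Brevidelli} for results in a range of dimensions quadratic in the genus. Testing the invariance of a subspace on standard Dehn twists, as in Appendix \ref{appendix_generation}, is a familiar argument in that subject. Cantat and Xie \cite{CX} consider the least dimension of a faithful algebraic action of $\Mod(\Sigma)$, for which character varieties give the upper bound $6g-6$. Corollary \ref{corollary2} concerns the more structured class of curve systems, and does not settle their question.

Finally, the passage from the dependence relations of Lemma \ref{lemma_triangle} to a parallel transport is a linear analogue of Hrushovski's group configuration (see \cite{Pillay}). That theorem suggested the construction, although it is not used in the proofs.

\end{document}
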